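\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\cb}{\mathcal B}
\newcommand{\ce}{\mathcal E}
\newcommand{\cs}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\begin{document}
\title{Prime values of almost all polynomials defining a given cubic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
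Using a large sieve for families of lines we prove the Bateman--Horn formula for almost all monic polynomials which define a fixed cubic field. For quartic and quintic fields we obtain a lower bound of the expected order.
\end{abstract}

\section{Introduction}

Let $f\in\Z[t]$ have degree $n$ and let $\nu_f(p)$ be the number of its roots modulo $p$. We call $f$ admissible if it is irreducible and $\nu_f(p)<p$ for every prime $p$. For such $f$, Bateman and Horn \cite{bh} conjectured that the number $\pi_f(X)$ of integers $1\leq t\leq X$ with $|f(t)|$ prime is asymptotic to
$$M_f(X)=\frac{X}{n\log X}\prod_p\frac{1-\nu_f(p)/p}{1-1/p}.$$
No case with $n\geq 2$ has been proved, but the formula is known for almost all members of several families. Baier and Zhao \cite{bz} treated $t^2+k$, and their range of $k$ was recently shortened by Grimmelt, Merikoski, Pandey and Pascadi \cite{gmpp}. Foo and Zhao \cite{fz} treated $t^3+k$. The family of all polynomials of a given degree was studied by Skorobogatov and Sofos \cite{ss} and by Browning, Sofos and Ter\"av\"ainen \cite{bst}. Each of these works averages over the constant coefficient, and so the field generated by a root of $f$ changes with $f$.

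That average is not available if the field is fixed. Fouvry and Iwaniec \cite{fi} nevertheless counted the primes $t^2+\ell^2$ with an arbitrary weight on $\ell$, which amounts to the Bateman--Horn formula for almost all monic polynomials defining $\Q(i)$. For imaginary quadratic fields Green and Sawhney \cite{gs} and Achenjang and Woo \cite{aw} have since shown that both variables may be taken prime. In higher degree Heath-Brown \cite{hb} and Maynard \cite{maynard} found prime values of norm forms in which some variables are set to zero, but at least two thirds of the variables must remain free. To our knowledge the analogue of Fouvry and Iwaniec's theorem, in which a single variable is free, has been open for every field of degree greater than $2$. We will prove it for all cubic fields.

Let $K$ be a number field of degree $n\geq 3$ with ring of integers $\OO$ and norm $N$. Fix an integral basis $v_1=1,v_2,\ldots,v_n$ and let $|\xi|$ be the largest absolute value of a coordinate of $\xi$. Put $U=\Z v_2+\cdots+\Z v_n$ and
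$$f_u(t)=N(t+u)\qquad(u\in U).$$
Every monic irreducible polynomial over $\Z$ which defines $K$ is an integer translate of some $f_u$. A positive proportion of the $f_u$ are admissible, for example those for which $u$ generates $K$ and is divisible by $n!$. We say that a statement holds for \emph{almost all} $u$ if, for every $A>0$, it holds for all but $O_A(X^{n-1}(\log X)^{-A})$ of the $u\in U$ with $|u|\leq X$ and $f_u$ admissible.

\begin{thm}\label{cubic}
Let $K$ be a cubic field. For almost all $u$ we have
$$\pi_{f_u}(X)=\left(1+O\left(\frac{(\log\log X)^3}{\log X}\right)\right)M_{f_u}(X).$$
\end{thm}

For $K=\Q(\sqrt[3]{2})$ these are the polynomials $t^3-6abt+2a^3+4b^3$. The exceptional set is small enough that $(a,b)$ may be confined to any set of density $(\log X)^{-A}$. In higher degree our conclusions are weaker, and for $n\geq 6$ we do not detect primes.

\begin{thm}\label{higher}
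The following hold for almost all $u$.
\begin{enumerate}
\item If $n=4$ then $\pi_{f_u}(X)\geq\frac23M_{f_u}(X)$, and if $n=5$ then $\pi_{f_u}(X)\geq\frac15M_{f_u}(X)$.
\item For any $n\geq 3$ there are at least $\frac23M_{f_u}(X)$ integers $1\leq t\leq X$ for which $|f_u(t)|$ is a product of exactly two primes.
\end{enumerate}
\end{thm}

Our estimates are uniform under additive twists in $t$. We can therefore also prove the Hardy--Littlewood formula for prime pairs in a cubic field for almost all \emph{rational} differences. There are only $O(X)$ of these among the $\gg X^3$ differences of size $X$. Let $r_K$ be the residue of $\zeta_K(s)$ at $s=1$, and let $\nu_h(\fp)$ be $1$ if $\fp\mid h$ and $2$ otherwise.

\begin{thm}\label{pairs}
Let $K$ be a cubic field and let $A>0$. For all but $O(X(\log X)^{-A})$ even integers $0<h\leq X$, the number of $\xi\in\OO$ with $|\xi|\leq X$ such that $\xi$ and $\xi+h$ are both prime elements is
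$$\left(1+O\left(\frac{(\log\log X)^3}{\log X}\right)\right)\frac{8X^3}{(3r_K\log X)^2}\prod_{\fp}\frac{1-\nu_h(\fp)/N\fp}{(1-1/N\fp)^2}.$$
In particular, almost all even rational integers are sums of two prime elements of $\OO$.
\end{thm}

The main step is a bilinear estimate. If $t+u=\alpha\beta$, where $\beta$ has prime norm, then as $t$ varies $\alpha$ runs through a coset of the lattice $\Z\cdot N(\beta)/\beta$. We show that an arbitrary sequence of coefficients attached to $\alpha$ is well distributed among these cosets, on average over $\beta$, once its major arc part has been removed. This is possible for $|N\beta|$ almost as large as $X$, which is the $n$th root of the size of $f_u(t)$. We also obtain a level of distribution a little beyond $X^{n/2}$. Duke, Friedlander and Iwaniec \cite{dfi} observed that bilinear information up to the cube root, together with linear information up to the square root, is just enough to count primes. This explains the special role of cubic fields. Our lower bounds use the simplest form of Harman's method \cite{harman}.

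Sums of arbitrary coefficients over a family of lattices were estimated with the large sieve by Fouvry and Iwaniec \cite{fi} and, for binary forms of higher degree, by Irving \cite[Theorem 2.1]{irving}. Our lattices have rank one, and we separate their directions by Weyl's method. The principle that a function which is nearly invariant in many directions must be structured also underlies the concatenation argument in \cite{gs}. For the linear sums we use the spacing of fractions in $K$, as in Huxley's large sieve \cite{huxley}.

We identify $K\otimes\R$ with $\R^n$ and $\OO$ with $\Z^n$ by means of our basis. We assume that $X$ is large and set
$$\LL=\log X,\qquad y=\exp\left((\log\log X)^3\right),\qquad z=X/y,\qquad\Omega=[-2X,2X]^n.$$
A box is a product of intervals contained in $\Omega$. We use $x\sim D$ to mean $D\leq x<2D$. Functions of ideals are evaluated at $\xi\neq 0$ through $\xi\OO$ and are taken to vanish at $\xi=0$. Their Dirichlet convolution is denoted by $*$, and they are divisor bounded if they are $O(\tau^{O(1)})$, where $\tau$ counts ideal divisors. The indicator function of the prime ideals is $\chi$, and $\chi_I$ is that of the prime ideals with norm in $I$. The letter $A$ denotes an arbitrarily large constant. Implied constants may depend on $A$, $K$ and the basis, and they are not effective.

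\section{A Large Sieve for Lines}

\subsection{Introduction}

Let $\T$ be the group of homomorphisms $\theta:\OO\to\R/\Z$. We identify it with $(\R/\Z)^n$ and write $\|\theta\|$ for the distance from $\theta$ to $0$ in the maximum norm. For a function $F$ on $\OO$ let
$$\hat F(\theta)=\sum_\xi F(\xi)e(\theta(\xi)).$$
The sums of $F(t+u)e(\gamma t)$ over $t$ are governed by the values of $\hat F$ on the slab
$$\cs(\gamma)=\{\theta\in\T:\|\theta(1)-\gamma\|\leq 1/X\}.$$
Let $\fM(Q)$ be the set of $\theta$ within $Q/X$ of a point of $\T$ of order at most $Q$. We call a function $F$, depending on $X$, \emph{diffuse} if for each $A$ there is a $C$ such that
$$\sup_\gamma\int_{\cs(\gamma)\setminus\fM(\LL^C)}|\hat F(\theta)|^2\,d\theta\ll X^n\LL^{-A}.$$
Whenever we establish this property it will be uniform in the boxes and dyadic ranges which occur, so that we may add together $\LL^{O(1)}$ such functions.

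\begin{thm}\label{linesieve}
Let $a$ be a divisor bounded function of ideals and let $\cb$ be a box.
\begin{enumerate}
\item If $a$ is supported on ideals of norm at most $X^{n/2+1/8}$ then $(a*1)1_\cb$ is diffuse.
\item If $b$ is bounded and supported on prime ideals of degree one with $y\leq N\fp\leq z$ then $(a*b)1_\cb$ is diffuse.
\end{enumerate}
\end{thm}

Parseval's identity gives only $X^n\LL^{O(1)}$ for the integrals in question. The limit $z$ in the second part is natural, since a line contains about $X/N\fp$ multiples of $\fp$.

We fix an integral ideal $\fc$ in each ideal class. By the unit theorem every nonzero ideal can be written as
\begin{equation}\label{generator}
\fd=\beta\fc,\qquad\text{with every conjugate of $\beta$ of size $\asymp(N\fd)^{1/n}$}.
\end{equation}
Hence $\fd$ has a basis of elements of size $O((N\fd)^{1/n})$, and it has $O(T^n/N\fd)$ nonzero elements of size at most $T$. Since $\tau^m\leq 1*\tau^m$ we deduce that
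\begin{equation}\label{moments}
\sum_{0<|\xi|\leq T}\tau(\xi)^m\ll_m T^n(\log T)^{O_m(1)}\qquad(T\geq 2).
\end{equation}

\begin{lem}\label{closure}
Let $F$ be a finitely supported function on $\OO$.
\begin{enumerate}
\item Suppose that for each $A$ there is a diffuse $F'$ with $\sum|F-F'|^2\ll X^n\LL^{-A}$. Then $F$ is diffuse.
\item If $F$ is diffuse and $\sum|F|^4\ll X^n\LL^{O(1)}$ then $F1_\cb$ is diffuse for any box $\cb$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from Parseval's identity. For the second, take a Schwartz function $k_0\geq 0$ on $\R^n$ of integral $1$ whose Fourier transform is supported in $[-1,1]^n$. Let $Y$ be a large power of $\LL$ and put
$$k(\xi)=(Y/X)^nk_0(Y\xi/X),\qquad w(\xi)=\sum_{\xi'\in\OO}k(\xi')1_\cb(\xi-\xi').$$
By Poisson summation $\sum k=1$ and $\hat k$ is supported on $\|\psi\|\leq Y/X$. Thus $0\leq w\leq 1$, $\hat w$ has its support in the same set, and $\int|\hat w|\leq\int|\hat 1_\cb|\ll\LL^n$. Translation by such a $\psi$ takes slabs to slabs and takes the complement of $\fM(Q+Y)$ into that of $\fM(Q)$. The transform of $Fw$ is the convolution of $\hat F$ with $\hat w$, so $Fw$ is diffuse by Minkowski's inequality. Finally
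$$\sum|w-1_\cb|\ll X^{n-1}\sum_{\xi'}k(\xi')|\xi'|\ll X^n/Y,$$
so Cauchy's inequality gives $\sum|Fw-F1_\cb|^2\ll X^nY^{-1/2}\LL^{O(1)}$. We now apply the first part.
\end{proof}

\subsection{The Linear Sum}

If $\eta\in\T$ has finite order we let $\fq(\eta)$ be the largest ideal on which it vanishes. The order of $\eta$ divides $N\fq(\eta)$. Both parts of Theorem \ref{linesieve} require a bound for
$$\Phi_D(\theta)=\frac{X^n}{D}\sum_{N\fq(\eta)\sim D}(1+X\|\theta-\eta\|)^{-2n}.$$

\begin{lem}\label{farey}
If $1\leq D\leq X^{n/2+1/8}$ then, uniformly in $\gamma$,
$$\int_{\cs(\gamma)}\Phi_D(\theta)^2\,d\theta\ll X^nD^{-1/(2n)}.$$
\end{lem}

\begin{proof}
Let $\eta\neq\eta'$ occur in the sum. Their difference lifts to a nonzero real linear form of size $\|\eta-\eta'\|$ which takes integer values on $\fq(\eta)\fq(\eta')$. This ideal has a basis of elements of size $O(D^{2/n})$, and the form cannot vanish on all of them. Therefore $\|\eta-\eta'\|\gg D^{-2/n}$. For $r\geq 1$ it follows that $O(r^n(1+D^2X^{-n}))$ of the $\eta$ lie within $r/X$ of any given point. In our range $D^2X^{-n}\leq D^{1/(2n)}$, and so
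$$\sup\Phi_D\ll X^nD^{-1+1/(2n)}.$$

To estimate $\int_{\cs(\gamma)}\Phi_D$ we use
$$(1+X\|\theta-\eta\|)^{-2n}\leq\prod_{i=1}^n(1+X\|\theta(v_i)-\eta(v_i)\|)^{-2}.$$
The integrals over $\theta(v_2),\ldots,\theta(v_n)$ contribute $O(X^{1-n})$. Fix $\fq$ with $N\fq\sim D$ and write $\fq\cap\Z=q\Z$ with $q>0$, so that $q^n\geq N\fq$. As $\eta$ runs over the points vanishing on $\fq$, the value $\eta(1)$ equals each multiple of $1/q$ exactly $N\fq/q$ times. Hence
$$\sum_{\fq(\eta)=\fq}(1+X\|\theta(1)-\eta(1)\|)^{-2}\ll\frac{D}{q}\left(1+\frac qX\right)\ll D^{1-1/n}.$$
There are $O(D)$ ideals $\fq$, and $\theta(1)$ lies in an interval of length $2/X$. We conclude that $\int_{\cs(\gamma)}\Phi_D\ll D^{1-1/n}$. Multiplying our two bounds gives the lemma.
\end{proof}

We can now prove the first part of Theorem \ref{linesieve}. Fix a smooth compactly supported function $W$ which equals $1$ on $[-2,2]^n$. By Lemma \ref{closure} and (\ref{moments}) it is enough to show that $W(\xi/X)(a*1)(\xi)$ is diffuse. By orthogonality this agrees for $\xi\neq 0$ with
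$$F(\xi)=W(\xi/X)\sum_\eta x_\eta e(-\eta(\xi)),\qquad x_\eta=\sum_{\fq(\eta)\mid\fd}\frac{a(\fd)}{N\fd}.$$
The value $F(0)$ is $O(X^{n/2+1/4})$. It may be ignored, since a slab has measure $2/X$. We have $x_\eta\ll N\fq(\eta)^{-1+1/(8n)}\LL^{O(1)}$, and Poisson summation gives
$$\hat F(\theta)\ll X^n\sum_\eta|x_\eta|(1+X\|\theta-\eta\|)^{-2n-1}.$$
If $\theta\notin\fM(Q)$ then each $\eta$ with $N\fq(\eta)\leq Q$ satisfies $X\|\theta-\eta\|>Q$. With $D$ running over powers of $2$ up to $X^{n/2+1/8}$ we therefore have
$$\hat F(\theta)\ll\LL^{O(1)}\left(Q^{-1}\sum_{D\leq Q/2}D^{1/(8n)}\Phi_D(\theta)+\sum_{D>Q/2}D^{1/(8n)}\Phi_D(\theta)\right).$$
By Lemma \ref{farey} the integral of $|\hat F|^2$ over $\cs(\gamma)\setminus\fM(Q)$ is $O(X^nQ^{-1/(4n)}\LL^{O(1)})$. This is sufficient when $Q$ is a large power of $\LL$.

\subsection{Transforming the Bilinear Sum}

We turn to the second part. After splitting $b$ into $O(\LL)$ pieces we may assume that the primes in its support lie in the class of a single $\fc$ and satisfy $N\fp\sim R$, where $y\leq R\leq z$. Write each of them as $\beta\fc$ according to (\ref{generator}), and let $\mathcal R\subseteq\fc^{-1}$ be the resulting set of $O(R)$ elements $\beta$. Put $M=XR^{-1/n}$. If $\xi\in\Omega\cap\beta\fc$ then $\alpha=\xi/\beta$ lies in $\fc$ and $|\alpha|\leq c_0M$ for a suitable constant $c_0$. Thus $a*b$ agrees on $\Omega$ with
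$$F(\xi)=\sum_{\beta\in\mathcal R}b(\beta\fc)\twosum{\alpha\in\fc,\ 0<|\alpha|\leq c_0M}{\alpha\beta=\xi}a(\alpha\fc^{-1}).$$
This is $O(\tau(\xi)^{O(1)})$ and is supported on $|\xi|\ll X$, so by Lemma \ref{closure} we need only show that $F$ is diffuse.

Let $\T_\fc$ be the group of homomorphisms $\phi:\fc\to\R/\Z$, identified with $(\R/\Z)^n$ using a fixed basis of $\fc$. Define $\theta_\beta\in\T_\fc$ by $\theta_\beta(\alpha)=\theta(\alpha\beta)$. Then
$$\hat F(\theta)=\sum_{\beta\in\mathcal R}b(\beta\fc)S(\theta_\beta),\qquad S(\phi)=\twosum{\alpha\in\fc}{0<|\alpha|\leq c_0M}a(\alpha\fc^{-1})e(\phi(\alpha)).$$
From (\ref{moments}) we have
\begin{equation}\label{Sbounds}
\sup|S|+\int_{\T_\fc}|S(\phi)|^2\,d\phi\ll X^nR^{-1}\LL^{O(1)}.
\end{equation}
Let $P$ be a large power of $\LL$, to be chosen in terms of $A$, and set
$$\fN=\{\phi\in\T_\fc:\|q\phi\|\leq P/M\text{ for some integer }1\leq q\leq P\}.$$
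We write $\hat F=S_1+S_2$, where $S_1(\theta)$ consists of the terms with $\theta_\beta\in\fN$.

Suppose that $\theta\notin\fM(P^2)$ and $\theta_\beta\in\fN$, and let $\fp=\beta\fc$. Lift $\theta$ to a real linear form. For some $q\leq P$ the form $\alpha\mapsto\theta(\alpha\beta)$ is within $O(P/M)$ of a form $\psi$ taking integer values on $q\fc$. Then $\eta(\xi)=\psi(\xi/\beta)$ defines a point of $\T$ with
$$\|\theta-\eta\|\ll P/X,\qquad\fq(\eta)\mid q\fp.$$
We cannot have $\fq(\eta)\mid q$, as $\theta$ would then lie in $\fM(P^2)$. So $\fp\mid\fq(\eta)$ and $R\leq N\fq(\eta)<2P^nR$. The last quantity is less than $R^2$, and hence $\eta$ determines $\fp$. It follows from (\ref{Sbounds}) that
$$S_1(\theta)\ll P^{3n}\LL^{O(1)}\sum_D\Phi_D(\theta),$$
where $D$ runs through $R,2R,4R,\ldots$ up to $2P^nR$. Lemma \ref{farey} now gives
\begin{equation}\label{S1}
\int_{\cs(\gamma)\setminus\fM(P^2)}|S_1|^2\,d\theta\ll X^nP^{6n}y^{-1/(2n)}\LL^{O(1)}\ll X^n\LL^{-A}.
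\end{equation}

For $S_2$ we begin with Cauchy's inequality,
$$|S_2(\theta)|^2\ll R\twosum{\beta\in\mathcal R}{\theta_\beta\notin\fN}|S(\theta_\beta)|^2.$$
Put
$$m(\beta)=N(\fc)N(\beta),\qquad\beta^*=m(\beta)/\beta.$$
If $\beta\in\mathcal R$ and $p=N(\beta\fc)$ then $m(\beta)=\pm p$ and $\beta^*\in\fc$. The map $\theta\mapsto\theta_\beta$ is a covering of $\T_\fc$ of degree $p$. Since $\OO/\beta\fc=\Z/p\Z$, the values of $\theta(1)$ on a fibre are equally spaced at distance $1/p>2/X$. The map is therefore injective on $\cs(\gamma)$, where it multiplies measure by $p$. Moreover $\theta_\beta(\beta^*)=m(\beta)\theta(1)$, so every $\phi$ in the image of $\cs(\gamma)$ satisfies
\begin{equation}\label{recurrence}
\|\phi(\beta^*)-\gamma m(\beta)\|\leq 2R/X.
\end{equation}
Let $r(\phi)$ be the number of $\beta\in\mathcal R$ for which (\ref{recurrence}) holds. Changing variables in each term we obtain
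\begin{equation}\label{S2}
\int_{\cs(\gamma)}|S_2|^2\,d\theta\ll\int_{\T_\fc\setminus\fN}r(\phi)|S(\phi)|^2\,d\phi\ll X^nR^{-1}\LL^{O(1)}\sup_{\phi\notin\fN}r(\phi).
\end{equation}

\subsection{Applying Weyl's Method}

The left side of (\ref{recurrence}) involves a polynomial in $\beta$. The following recurrence lemma is of a known type, (see Green and Tao \cite{gt}). We include a proof of the form we need.

\begin{lem}\label{weyl}
For each $d$ there is a constant $C$ with the following property. Let $0<\delta\leq\frac12$, $0<\epsilon\leq\delta^C$ and $L\geq\delta^{-C}$. Let $H$ be a real polynomial in $n$ variables of degree at most $d$. Suppose that its values modulo $1$ lie in an interval of length $\epsilon$ on a set $E$ of at least $\delta L^n$ integer points of $[-L,L]^n$. Then there is a positive integer $q\leq\delta^{-C}$ such that
$$\|qc\|\leq\delta^{-C}\epsilon L^{-j}$$
whenever $c$ is the coefficient in $H$ of a monomial of degree $j\geq 1$.
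\end{lem}

\begin{proof}
First suppose that $\|ch\|\leq\epsilon$ for at least $\delta L$ integers $|h|\leq 2L$. Two of them differ by a positive $q\ll\delta^{-1}$, so $\sigma=\|qc\|\leq 2\epsilon$. If $\sigma>0$ then each residue class modulo $q$ contains $O((1+\sigma L/q)\epsilon/\sigma)$ of our integers. Thus $\delta L\ll q\epsilon/\sigma+\epsilon L$, and in any case
\begin{equation}\label{linear}
\|qc\|\ll\delta^{-2}\epsilon/L.
\end{equation}

Now consider a monomial $x_{i_1}\cdots x_{i_d}$, and let $\mathbf e_i$ be the coordinate vectors. By $d$ applications of Cauchy's inequality there are $\gg\delta^{2^d}L^{n+d}$ choices of $x,h_1,\ldots,h_d$ such that $x+\sum_{j\in J}h_j\mathbf e_{i_j}\in E$ for all $J\subseteq\{1,\ldots,d\}$. Differencing $H$ we find that
$$\|c'h_1\cdots h_d\|\leq 2^d\epsilon$$
for $\gg\delta^{2^d}L^d$ tuples with $|h_j|\leq 2L$. Here $c'$ is the coefficient of our monomial multiplied by a positive integer not exceeding $d!$. We may apply (\ref{linear}) in the variable $h_d$ for $\delta^{O(1)}L^{d-1}$ choices of the other variables, and keep those choices which give the most frequent $q$. Repeating this with $h_{d-1},\ldots,h_1$, and then with the other monomials of degree $d$, we get the required bound for $j=d$ with some $q\leq\delta^{-O(1)}$.

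Some residue class modulo $q$ contains at least $\delta q^{-n}L^n$ points of $E$. On these the part of $H$ of degree $d$ is within $\delta^{-O(1)}\epsilon$ of a constant modulo $1$. The remaining part of $H$ therefore satisfies the hypotheses with $\delta^{O(1)}$ and $\delta^{-O(1)}\epsilon$ in place of $\delta$ and $\epsilon$. The lemma follows by induction on $d$.
\end{proof}

Let $x$ be the coordinate vector of $\beta$ in a fixed basis of $\fc^{-1}$. Then $m(\beta)$ is a form of degree $n$ in $x$. The coordinates of $\beta^*$ in our basis of $\fc$ are forms $H_1(x),\ldots,H_n(x)$ of degree $n-1$ with rational coefficients. They are linearly independent, because every element of $K^\times$ is a rational multiple of some $\beta^*$. The expression in (\ref{recurrence}) is
$$H(x)=\sum_{i=1}^n\phi_iH_i(x)-\gamma m(\beta),$$
where the $\phi_i$ are real numbers representing the coordinates of $\phi$. By the linear independence there is a fixed positive integer $q_0$ such that each $q_0\phi_i$ is a fixed integral combination of the coefficients of $H$ of degree $n-1$.

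Suppose that $r(\phi)>R\LL^{-A}$. We apply Lemma \ref{weyl} with $L\asymp R^{1/n}$, $\delta\asymp\LL^{-A}$ and $\epsilon=4R/X$. Its hypotheses hold since $y\leq R\leq X/y$. We obtain a $q\leq\LL^{O_A(1)}$ with
$$\|qq_0\phi\|\ll\LL^{O_A(1)}\frac{R}{X}R^{-(n-1)/n}=\frac{\LL^{O_A(1)}}{M}.$$
This means that $\phi\in\fN$, provided that $P$ is a large enough power of $\LL$. The right side of (\ref{S2}) is therefore $O(X^n\LL^{O(1)-A})$. Together with (\ref{S1}) this proves the second part of Theorem \ref{linesieve}.

\section{Distribution on Lines}

Let $\rho$ be the indicator function of the ideals with no prime factor of norm less than $z$. We will study the functions
$$g_I=\rho-\chi_I*\rho,\qquad g_*=\chi_{[X^{1/2},z]}*\chi_{[z,X^{n+1}]},$$
where $I$ is any subinterval of $[z,X^{n/2+1/10}]$. They are bounded on $\Omega$. For $s\geq\log(X^n/y)$ we define the corresponding densities by
$$G_I(s)=\frac{1}{\log z}\left(\omega\left(\frac{s}{\log z}\right)-\int_{e^v\in I}\omega\left(\frac{s-v}{\log z}\right)\frac{dv}{v}\right),\qquad G_*(s)=\int_{\LL/2}^{\log z}\frac{dv}{v(s-v)},$$
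and we set them equal to $0$ for smaller $s$. Here $\omega$ is Buchstab's function, which is bounded and Lipschitz on $[1,\infty)$.

Let $\rho_0$ be the indicator function of the ideals whose norm has no prime factor $p\leq y$, and put
$$\Psi=\rho_0\prod_{p\leq y}(1-1/p)^{-1}.$$
If $g$ is one of our functions and $G$ is its density then we expect $g$ to behave like
$$g^\sharp(\xi)=G(\log|N\xi|)\Psi(\xi).$$
To measure the difference along lines we write
$$J_F(\gamma)=\sum_{u\in U}\left|\sum_{t\in\Z}F(t+u)e(\gamma t)\right|^2.$$

\begin{thm}\label{lines}
Let $g$ be $g_I$ or $g_*$, let $\cb$ be a box and put $F=(g-g^\sharp)1_\cb$. For any $A>0$ we have, uniformly in $I$, $\cb$ and $\gamma$,
$$J_F(\gamma)\ll X^{n+1}\LL^{-A}.$$
\end{thm}

We make three preliminary observations. Firstly, let $\ce$ be the set of $\xi\in\Omega\cap\OO$ for which either $|N\xi|\leq X^n/y$ or $p^2\mid N\xi$ for a prime $p>y$. In the former case, if $\xi=t+u$ then $t$ is within $Xy^{-1/n}$ of a root of $f_u$. In the latter $\xi$ is divisible by one of $O(1)$ ideals of norm at least $p^2$. Hence
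\begin{equation}\label{Esmall}
\#\ce\ll X^ny^{-1/n}.
\end{equation}
By (\ref{moments}) the sum over $\ce$ of any divisor bounded function is $O(X^n\LL^{-A})$.

Secondly, the prime ideal theorem with its classical error term gives
\begin{equation}\label{mertens}
\prod_{p>y}(1-1/p)^{-1}\prod_{\fp\mid p}(1-1/N\fp)=1+O(\LL^{-A}).
\end{equation}
The same product over all $p$ is $r_K^{-1}$, so the product over $p\leq y$ is $r_K^{-1}+O(\LL^{-A})$.

Thirdly, divide $\Omega$ into cubes of side about $X\LL^{-2B}$, for a constant $B$. On all but a proportion $O(\LL^{-B})$ of them every conjugate of $\xi$ has size at least $X\LL^{-B}$, and then $\log|N\xi|$ varies by $O(\LL^{-B})$. It follows that $G(\log|N\xi|)$ is \emph{slowly varying}. By this we mean that it is bounded and that, for every $B$, it is within $O(\LL^{-B})$ of a constant on all but a proportion $O(\LL^{-B})$ of the cubes.

\begin{lem}\label{minor}
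The functions $g1_\cb$ and $g^\sharp1_\cb$ are diffuse.
\end{lem}

\begin{proof}
Let $k=[\LL^{1/2}]$ and let $\mu_0$ be the restriction of the M\"obius function to products of at most $k$ prime ideals lying above primes $p\leq y$. It is supported on norms at most $y^{nk}=X^{o(1)}$. We have $\rho_0=\mu_0*1$ except at ideals with more than $k$ prime factors, and so
\begin{equation}\label{brun}
|\rho_0-\mu_0*1|\leq 2^{-k}\tau^2.
\end{equation}
By Theorem \ref{linesieve} and Lemma \ref{closure} the restriction of $\Psi$ to any box is diffuse. Since $G(\log|N\xi|)$ is slowly varying, the first part of Lemma \ref{closure} shows that $g^\sharp1_\cb$ is diffuse.

Outside $\ce$ only prime ideals of degree one contribute to $g_*$. This function is therefore covered by the second part of Theorem \ref{linesieve}.

For $g_I$ we use Ramar\'e's identity, as in \cite{mr}. Let $b$ be the indicator function of the prime ideals of degree one with $y<N\fp<z$, and put $a=\rho_0/(1+b*1)$. On the divisors of any $\xi\in\Omega\setminus\ce$ we have
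$$\rho=\rho_0-a*b.$$
Indeed, all three terms vanish if $\rho_0=0$. If $\rho_0=1$ and there are $j$ prime factors in the support of $b$, then $\rho=1$ when $j=0$, whilst for $j\geq 1$ the convolution has $j$ terms equal to $1/j$. Now $g_I=\lambda*\rho$, where $\lambda$ is $1$ at the unit ideal and $-\chi_I$ elsewhere. By (\ref{moments}), (\ref{Esmall}) and (\ref{brun}) it differs from
$$(\lambda*\mu_0)*1-(\lambda*a)*b$$
by a function whose square has sum $O(X^n\LL^{-A})$ over $\Omega$. As $\lambda*\mu_0$ is supported on norms at most $X^{n/2+1/10+o(1)}$, Theorem \ref{linesieve} applies to both terms.
\end{proof}

On the major arcs we use Mitsui's prime number theorem \cite{mitsui}, in the form for convex sets given by Kai \cite{kai}. Write $\varphi(q)=\#(\OO/q\OO)^\times$. Let $\fc$ be a fixed ideal, let $\mathcal C\subseteq[-T,T]^n$ be convex, let $q\leq(\log T)^A$ and suppose that $\alpha_0$ generates the $\OO$-module $\fc/q\fc$. The theorem states that
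\begin{equation}\label{mitsui}
\sum_{\alpha\in\mathcal C\cap(\alpha_0+q\fc)}\chi(\alpha\fc^{-1})\log N(\alpha\fc^{-1})=\frac{\vol\mathcal C}{r_K\varphi(q)N\fc}+O\left(\frac{T^n}{(\log T)^A}\right).
\end{equation}

\begin{lem}\label{major}
For any box $\cb$, any positive integer $q\leq\LL^A$ and any $\xi_0\in\OO$ we have
$$\twosum{\xi\in\cb}{\xi\equiv\xi_0\pmod q}\left(g(\xi)-g^\sharp(\xi)\right)\ll X^n\LL^{-A}.$$
\end{lem}

\begin{proof}
Both $g$ and $g^\sharp$ vanish on the residue class unless $\xi_0$ is coprime to $q$, so we assume that it is. We will show that the sum of each is
\begin{equation}\label{mainterm}
\frac{1}{r_K\varphi(q)}\int_\cb G(\log|N\xi|)\,d\xi+O(X^n\LL^{-A}).
\end{equation}
By the fundamental lemma of the sieve and (\ref{mertens}), the sum of $\Psi$ over the residue class in any box $\cb'$ is $\vol\cb'/(r_K\varphi(q))+O(X^n\LL^{-A'})$ for every $A'$. Subdividing $\cb$ gives (\ref{mainterm}) for $g^\sharp$.

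Next consider $\chi_{I_1}*\cdots*\chi_{I_j}$, where $1\leq j\leq n+1$ and the $I_i$ are subintervals of $[X^{1/2},X^{n+1}]$. Let $h_I(s)$ be $1/s$ if $e^s\in I$ and $0$ otherwise. Fix the last $j-1$ prime ideals and call their product $\fm$. It is coprime to $q$, and we may assume that $N\fm\ll X^{n-1/2}$. Write $\fm=\beta\fc$ as in (\ref{generator}) and apply (\ref{mitsui}) to $\beta^{-1}\cb'$, with $T\asymp X(N\fm)^{-1/n}\gg X^{1/(2n)}$. This gives
$$\twosum{\xi\in\cb'\cap\fm}{\xi\equiv\xi_0\pmod q}\chi(\xi\fm^{-1})\log N(\xi\fm^{-1})=\frac{\vol\cb'}{r_K\varphi(q)N\fm}+O\left(\frac{X^n\LL^{-A'}}{N\fm}\right).$$
The function $h_{I_1}(\log|N\xi|-\log N\fm)$ is slowly varying, uniformly in $\fm$, because its jumps lie on at most four hypersurfaces of degree $n$. Subdividing $\cb$ again, we see that $\fm$ contributes
$$\frac{1}{r_K\varphi(q)N\fm}\int_\cb h_{I_1}(\log|N\xi|-\log N\fm)\,d\xi+O\left(\frac{X^n\LL^{-A}}{N\fm}\right).$$
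We sum over the $j-1$ prime ideals one at a time, using the prime ideal theorem and partial summation. The result is (\ref{mainterm}) with $G$ replaced by $h_{I_1}\star\cdots\star h_{I_j}$, where $\star$ is convolution on $\R$.

The region $|N\xi|\leq X^n/y$ makes a negligible contribution to all these integrals, so this proves the lemma for $g_*$. For $g_I$ put $I_0=[z,X^{n+1}]$. On the divisors of any $\xi\in\Omega\setminus\ce$ we have $\rho=\sum_{j=0}^n\chi_{I_0}^{*j}/j!$, and the term $j=0$ contributes nothing to $g_I(\xi)$. The lemma now follows from the standard formula
$$\sum_{j\geq 1}\frac{h_{I_0}^{\star j}(s)}{j!}=\frac{1}{\log z}\,\omega\left(\frac{s}{\log z}\right)\qquad(\log z\leq s\leq(n+1)\LL).$$
\end{proof}

We can now prove Theorem \ref{lines}. By Lemma \ref{minor} we may choose $Q=\LL^C$ so that the integral of $|\hat F|^2$ over $\cs(\gamma)\setminus\fM(Q)$ is $O(X^n\LL^{-A})$. The set $\fM(Q)$ has measure $O(Q^{2n+1}X^{-n})$. Splitting into residue classes and using Lemma \ref{major} with partial summation, we see that $\hat F\ll X^n\LL^{-A'}$ on this set, for every $A'$. By Parseval's identity in the variable $u$ we therefore have, for all $\gamma$,
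$$\int_{\gamma-1/X}^{\gamma+1/X}J_F(\gamma')\,d\gamma'=\int_{\cs(\gamma)}|\hat F(\theta)|^2\,d\theta\ll X^n\LL^{-A}.$$
The function $J_F$ is a nonnegative trigonometric polynomial of degree at most $4X$. It is thus equal to its convolution with a de la Vall\'ee Poussin kernel of size $O(X(1+X\|\gamma\|)^{-2})$. It follows that $J_F(\gamma)\ll X^{n+1}\LL^{-A}$, as required.

\section{Proof of Theorems \ref{cubic} and \ref{higher}}

Let $Z^2$ be the maximum of $|N\xi|$ on $\Omega$, so that $Z\asymp X^{n/2}$. We take $g^-=g_{[z,Z]}$ and, when $n=3$, $g^+=g_{[Xy,Z/y]}$. Note that
$$g_I(\xi)=\rho(\xi)\left(1-\#\{\fp\mid\xi:N\fp\in I\}\right).$$
We claim that
\begin{equation}\label{sandwich}
g^-(\xi)\leq\chi(\xi)\leq g^+(\xi)\qquad(\xi\in\Omega\setminus\ce).
\end{equation}
The lower bound holds because a composite ideal of norm at most $Z^2$ has a prime factor of norm at most $Z$. For the upper bound we have $|N\xi|>X^3/y>(Z/y)^2$, so $g^+(\xi)=1$ when $\xi$ is prime. If $g^+(\xi)$ were negative then $\xi$ would have two prime factors with norms in $[Xy,Z/y]$, and their cofactor would be nontrivial and of norm at least $z$. This would give $|N\xi|\geq X^3y>Z^2$, which is impossible.

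Write $\Delta=(\log y)/\LL$. For $\xi\in\Omega\setminus\ce$ we have $\log|N\xi|=(n+O(\Delta))\log z$. Therefore, for each of $g=g^-,g^+,g_*$,
\begin{equation}\label{kappa}
g^\sharp(\xi)=\frac{\kappa+O(\Delta)}{n\LL}\Psi(\xi)\qquad(\xi\in\Omega\setminus\ce).
\end{equation}
For $g^\pm$ the constant $\kappa$ is
$$\kappa_n=n\omega(n)-n\int_1^{n/2}\omega(n-v)\frac{dv}{v},$$
and for $g_*$ it is
$$\int_{1/2}^1\frac{n\,dv}{v(n-v)}=\log\frac{2n-1}{n-1}>\log 2>\frac23.$$
Since $3\omega(3)=1+\log 2$ and $\omega(x)=1/x$ on $[1,2]$ we have
$$\kappa_3=1+\log 2-\int_1^{3/2}\frac{3\,dv}{v(3-v)}=1.$$
It is known that $\omega(x)<0.5672$ for $x\geq 2$ and that $\omega(4)$ and $\omega(5)$ both exceed $0.561$, (see \cite{cg}). Hence
$$\kappa_4>4(0.561-0.5672\log 2)>0.67,\qquad\kappa_5>5\left(0.561-0.5672\log\tfrac52\right)>0.206.$$

Now let $f=f_u$ be admissible, with $|u|\leq X$. As $\nu_f(p)\leq\min(n,p-1)$, the fundamental lemma gives, uniformly in $u$,
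$$\sum_{1\leq t\leq X}\Psi(t+u)=\left(1+O(\LL^{-1})\right)X\prod_{p\leq y}\frac{1-\nu_f(p)/p}{1-1/p}.$$
The product is $\gg(\log y)^{-n}\gg\LL^{-1}$. If $p$ does not divide the discriminant of $f$ then $\nu_f(p)$ is the number of prime ideals of degree one above $p$. The discriminant is nonzero and of size $X^{O(1)}$, so it has $O(\LL)$ prime factors. By (\ref{mertens}) we may therefore extend the product to all $p$, at the cost of a factor $1+O(\LL^{-1})$. We conclude that
\begin{equation}\label{linemain}
\frac{1}{n\LL}\sum_{1\leq t\leq X}\Psi(t+u)=\left(1+O(\LL^{-1})\right)M_f(X),\qquad M_f(X)\gg X\LL^{-2}.
\end{equation}

We apply Theorem \ref{lines} with $\gamma=0$ and $\cb=[1,X]\times[-X,X]^{n-1}$. It shows that, for almost all $u$, the sum of $(g-g^\sharp)(t+u)$ over $1\leq t\leq X$ is $O(X\LL^{-4})$ for each of our functions $g$. By (\ref{Esmall}) we also know, for almost all $u$, that at most $X\LL^{-5}$ of the points $t+u$ lie in $\ce$. For these $u$ it follows from (\ref{kappa}) and (\ref{linemain}) that
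$$\twosum{1\leq t\leq X}{t+u\notin\ce}g(t+u)=(\kappa+O(\Delta))M_{f_u}(X).$$
If $\xi\in\Omega\setminus\ce$ then $\chi(\xi)=1$ exactly when $|N\xi|$ is prime. Theorem \ref{cubic} and the first part of Theorem \ref{higher} thus follow from (\ref{sandwich}). For the same $\xi$ we have $g_*(\xi)\leq 1$, and $g_*(\xi)=0$ unless $|N\xi|$ is a product of two primes. This gives the second part of Theorem \ref{higher}.

\section{Proof of Theorem \ref{pairs}}

For real functions $F,F'$ on $\OO$ and $h\in\Z$ let
$$C_h(F,F')=\sum_\xi F(\xi)F'(\xi+h).$$
Cauchy's inequality in the variable $u$ shows that $|\sum_hC_h(F,F')e(\gamma h)|^2\leq J_F(\gamma)J_{F'}(\gamma)$. Integrating over $\gamma$ we get
\begin{equation}\label{correlation}
\sum_h|C_h(F,F')|^2\leq\left(\sup_\gamma J_F(\gamma)\right)\sum_\xi|F'(\xi)|^2,
\end{equation}
and the same holds with $F$ and $F'$ interchanged on the right.

Let $n=3$ and $\cb=[-X,X]^3$, and let each of $g_1,g_2$ be $g^+$ or $g^-$. We apply (\ref{correlation}) to the pairs $((g_1-g_1^\sharp)1_\cb,\,g_21_\Omega)$ and $(g_1^\sharp1_\cb,\,(g_2-g_2^\sharp)1_\Omega)$. Theorem \ref{lines} then gives
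$$\sum_{0<h\leq X}\left|\sum_{\xi\in\cb}\left(g_1(\xi)g_2(\xi+h)-g_1^\sharp(\xi)g_2^\sharp(\xi+h)\right)\right|^2\ll X^7\LL^{-A-6}.$$
The inner sum is therefore $O(X^3\LL^{-3})$ for all but $O(X\LL^{-A})$ values of $h$.

Let $\mathfrak S(h)$ be the product over $\fp$ in Theorem \ref{pairs}. For even $h$ we have $\mathfrak S(h)\gg 1$, and the prime ideals above primes $p>y$ contribute a factor $1+O(\LL/y)$. The fundamental lemma and (\ref{mertens}) give
$$\sum_{\xi\in\cb}\Psi(\xi)\Psi(\xi+h)=\left(1+O(\LL^{-1})\right)8X^3r_K^{-2}\mathfrak S(h).$$
Using (\ref{Esmall}), (\ref{kappa}) and $\kappa_3=1$ we deduce that, for even $h$ outside the exceptional set,
\begin{equation}\label{pairsum}
\sum_{\xi\in\cb}g_1(\xi)g_2(\xi+h)=(1+O(\Delta))\frac{8X^3\mathfrak S(h)}{(3r_K\LL)^2}.
\end{equation}

Finally suppose that neither $\xi$ nor $\xi'=\xi+h$ lies in $\ce$. By (\ref{sandwich}) we have $g^+\geq 0$ at both points and $(g^+-\chi)(\xi)\,(g^+-\chi)(\xi')\geq 0$. These yield the vector sieve inequalities of Br\"udern and Fouvry \cite{bf},
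$$g^+(\xi)g^-(\xi')+g^-(\xi)g^+(\xi')-g^+(\xi)g^+(\xi')\leq\chi(\xi)\chi(\xi')\leq g^+(\xi)g^+(\xi').$$
We sum over $\xi\in\cb$, the omitted points being negligible by (\ref{Esmall}). By (\ref{pairsum}) the two outer sums have the same asymptotic formula, and Theorem \ref{pairs} follows.

\end{document}
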